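\documentclass[12pt]{article}

\usepackage{mathptmx,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}

\newcommand{\nid}{\noindent}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\B}[1]{\mathbf{#1}}
\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\Z}{\B{Z}}
\newcommand{\Q}{\B{Q}}
\newcommand{\R}{\B{R}}
\newcommand{\C}{\B{C}}
\newcommand{\F}{\B{F}}
\newcommand{\eps}{\varepsilon}

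\begin{document}

\title{\textbf{The growth of isospectral families of\\ locally symmetric manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\nid Let $X$ be a symmetric space of non-compact type that has irreducible compact quotients. We prove three results on the number of such quotients that can share a spectrum. First, for all large $t$ there are $t^{c\log t}$ closed, isospectral, non-isometric quotients of volume at most $t$. In higher rank this is optimal up to the constant $c$, subject in types $\mathrm{A}_n$, $\mathrm{D}_4$, $\mathrm{E}_6$ to standard conjectures on arithmetic groups. Second, a finite group has at most $n^{(1/4+o(1))\log_2 n}$ pairwise almost conjugate subgroups of index $n$, and the constant $1/4$ is sharp. Thus our lower bound is optimal for Sunada's method, up to $c$, on every $X$. Finally, our families extend to infinite towers that are isospectral and non-isometric at every level.
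\end{abstract}

\nid keywords: \emph{almost conjugate subgroups, class field tower, intersecting code, Sunada's method, symmetric space.}\smallskip

\nid MSC code: 58J53, 22E40, 20D60

\section{Introduction and main results}

\nid Closed Riemannian manifolds are called \emph{isospectral} when their Laplacians have the same eigenvalues with the same multiplicities. Vign\'eras \cite{Vigneras} found the first non-isometric hyperbolic examples. Most later examples come from the group theoretic method of Sunada \cite{Sunada}, which Spatzier \cite{Spatzier} applied to a wide class of locally symmetric manifolds. This article concerns the number of locally symmetric manifolds that can share one spectrum.\smallskip

\nid Throughout, $G$ is a non-trivial connected semisimple Lie group with trivial center and no compact factors, and $X$ is its symmetric space. We assume that $G$ is \emph{isotypic}, meaning that all the simple factors of $\Lie(G)\otimes\C$ have the same type. This is the condition for $G$ to contain irreducible lattices, and it holds when $G$ is simple. An \emph{$X$--manifold} is a closed, irreducible manifold with universal cover $X$. Following McReynolds \cite{McR}, we write $\SD_X(t)$ for the largest number of pairwise isospectral, non-isometric $X$--manifolds of volume at most $t$.\smallskip

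\nid Brooks, Gornet, and Gustafson \cite{BGG} obtained lower bounds of the form $t^{c\log t}$ for Riemann surfaces. McReynolds \cite{McR} extended these to real hyperbolic spaces and the complex hyperbolic plane. For every simple $G$ and every $r$, he also proved that $\SD_X(t)\geq t^r$ along an increasing sequence of $t$. The best general bound known to us is due to Belolipetsky and Linowitz \cite{BLi}, who obtained $t^{c\log t/(\log\log t)^2}$ when $G$ is not of type $\mathrm{A}_1$. Our first result removes both the $\log\log t$ factors and the restriction on the type.

\begin{thm}\label{Lower}
There is a constant $c=c(X)>0$ such that, for all sufficiently large $t$,
\[ \SD_X(t)\geq t^{c\log t}. \]
\end{thm}

\nid The bound is new for all $X$ of rank at least two, for complex hyperbolic spaces of dimension at least three, for quaternionic hyperbolic spaces, and for the Cayley plane. It proves, in a stronger form, the conjecture of \cite{BLi} that their bound also holds for products of groups of type $\mathrm{A}_1$. It was observed in \cite{BLi} that the rate $t^{c\log t}$ would follow from the existence of suitable number fields with bounded root discriminant and a fixed inert prime. We do not construct such fields. Our argument works however the prime splits.\smallskip

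\nid In higher rank, Belolipetsky and Lubotzky \cite{BLu} showed that the number of \emph{all} irreducible lattices of covolume at most $t$ grows at the same rate. Theorem \ref{Lower} therefore determines the order of $\log \SD_X(t)$.

\begin{cor}\label{HigherRank}
Let $X$ have rank at least two. If $G$ is of type $\mathrm{A}_n$, $\mathrm{D}_4$, or $\mathrm{E}_6$, assume Serre's congruence subgroup conjecture and the Margulis--Platonov conjecture for the irreducible lattices in $G$. Then there are constants $c,C>0$ such that, for all sufficiently large $t$,
\[ t^{c\log t}\leq \SD_X(t)\leq t^{C\log t}. \]
\end{cor}

\nid A proof of the Margulis--Platonov conjecture has recently been announced in \cite{MP}. We make no use of it.\smallskip

\nid Counting all manifolds cannot give such an upper bound in general, as the number of real hyperbolic manifolds grows super-exponentially with the volume. Our second result bounds instead what Sunada's method can produce. Subgroups $H_1,H_2$ of a finite group $Q$ are \emph{almost conjugate} if they meet each conjugacy class of $Q$ in the same number of elements. Equivalently, the representations $\C[Q/H_1]$ and $\C[Q/H_2]$ are isomorphic. All logarithms in this article are to base $2$.

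\begin{thm}\label{Upper}
Let $V$ be a complex representation of dimension at most $n$ of a finite group $Q$. The number of subgroups $H$ of $Q$ for which $\C[Q/H]$ embeds in $V$ is at most
\[ n^{(\frac14+o(1))\log n}, \]
where $o(1)$ depends only on $n$. In particular, this bounds the size of any set of pairwise almost conjugate subgroups of index at most $n$.
\end{thm}

\nid The subgroups used in \cite{BGG} show that $1/4$ cannot be lowered, even in the last assertion. When $V$ is the regular representation, Theorem \ref{Upper} is the bound of Borovik, Pyber, and Shalev \cite{BPS} for the number of subgroups of a group of order $n$. In our setting the order of $Q$ can be as large as $n!$. The proof does not use the classification of finite simple groups.\smallskip

\nid By a \emph{Sunada family} we mean a set of manifolds $H_i\backslash M$, where $M$ is a closed connected manifold and the $H_i$ are pairwise almost conjugate, freely acting subgroups of a finite group $Q$ of isometries of $M$. We do not require $Q$ to act freely. Let $\SD^*_X(t)$ be the largest number of isometry classes in a Sunada family of $X$--manifolds of volume at most $t$, so that $\SD^*_X(t)\leq\SD_X(t)$.

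\begin{thm}\label{SunadaGrowth}
For every $X$ and all sufficiently large $t$,
\[ t^{c\log t}\leq \SD^*_X(t)\leq t^{(\frac14+o(1))\log t}. \]
If $X$ is a real hyperbolic space or the complex hyperbolic plane, then
\[ \lim_{t\to\infty}\frac{\log \SD^*_X(t)}{(\log t)^2}=\frac14. \]
\end{thm}

\nid It is natural to expect that $\log\SD_X(t)$ has order $(\log t)^2$ for every $X$. We do not prove the upper half of this statement in rank one, and in types $\mathrm{A}_n$, $\mathrm{D}_4$, $\mathrm{E}_6$ it remains conditional. By Theorem \ref{SunadaGrowth}, a counterexample could not consist of Sunada families.\smallskip

\nid Pairs of isospectral towers were constructed for every simple $G$ in \cite{McR}. Our last result gives $t^{c\log t}$ towers at once.

\begin{thm}\label{Towers}
There is $c=c(X)>0$ such that, for all sufficiently large $t$, there exist $n\geq t^{c\log t}$ infinite towers of finite covers
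\[ M_{i,0}\longleftarrow M_{i,1}\longleftarrow M_{i,2}\longleftarrow\cdots \qquad (1\leq i\leq n) \]
of $X$--manifolds with $\vol(M_{i,0})\leq t$, in which $M_{1,j},\dots,M_{n,j}$ are pairwise isospectral and non-isometric for each $j$.
\end{thm}

\paragraph{Notation.}

For a number field $k$, we write $\Cal{O}_k$ for the ring of integers and $D_k$ for the absolute value of the discriminant. The \emph{root discriminant} is $D_k^{1/[k:\Q]}$. At a finite place $\nu$, the completion, its valuation ring, and its residue field are $k_\nu$, $\Cal{O}_\nu$, and $\F_\nu$, and $q_\nu=\abs{\F_\nu}$. We let $N$ be the dimension of a simple factor of $\Lie(G)\otimes\C$, and $c_X$ the index of $G$ in $\Isom(X)$. If a group $B$ acts linearly on $W$, then $W^B$ is the space of fixed vectors.

\section{Sunada's method}

\nid In this section we construct the almost conjugate subgroups behind Theorem \ref{Lower}.

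\paragraph{1. Sunada's theorem.}

We use the following form of the main result of \cite{Sunada}.

\begin{thm}[Sunada]\label{Sunada}
The members of a Sunada family are pairwise isospectral.
\end{thm}

\nid Indeed, if $E$ is an eigenspace of the Laplacian of $M$, then the corresponding multiplicity on $H\backslash M$ is $\dim E^H=\dim\mathrm{Hom}_Q(\C[Q/H],E)$. The same holds for differential forms of every degree. A surjective homomorphism carries almost conjugate subgroups to almost conjugate subgroups, so we may also allow $Q$ to act on $M$ with a kernel.

\paragraph{2. Heisenberg groups over finite rings.}

Let $R$ be a finite commutative ring and $N_3(R)$ the group of upper triangular unipotent $3\times3$ matrices over $R$. The matrices
\[ (x,z)=\begin{pmatrix}1&x&z\\0&1&0\\0&0&1\end{pmatrix} \]
form a normal subgroup isomorphic to $R^2$. Conjugation acts on it by the \emph{shears}
\[ (x,z)\longmapsto (x,z+xy),\qquad y\in R. \]
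If $R$ is a field and $f\colon R\to R$ is additive, each element $(x,f(x))$ is a shear of $(x,0)$. Hence the graphs of the maps $f$ are pairwise almost conjugate. This is the construction of Brooks, Gornet, and Gustafson \cite{BGG}. For $R=\F_{2^m}$ it gives $2^{m^2}$ subgroups of index $4^m$, which shows that Theorem \ref{Upper} is sharp.\smallskip

\nid For $R=\F_p^d$ the construction collapses. Here $(x,f(x))$ is a shear of $(x,0)$ for all $x$ only when $f$ is multiplication by an element of $R$. This is the reason that primes of large residue degree are needed in \cite{McR} and \cite{BLi}. We get around this by restricting $x$ to a code and prescribing $z$ only modulo the dual code.

\paragraph{3. Intersecting codes.}

Let $p\geq17$ be a prime, and let $R$ be a product of finite fields of characteristic $p$ with $\dim_{\F_p}R=d$. The form $\tr_{R/\F_p}(xy)$ is non-degenerate, and $\perp$ will refer to this form. Note that $(xR)^\perp=\Ann(x)$.

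\begin{lemma}\label{Code}
There is an $\F_p$--subspace $\Cal{C}$ of $R$ with $\dim\Cal{C}\geq d/4$ such that $xR+\Cal{C}^\perp=R$ for every non-zero $x$ in $\Cal{C}$.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the ideals of $R$ of dimension at most $d/2$. As $R$ has at most $2^d$ ideals, $\abs{Y}\leq 2^dp^{d/2}\leq p^{3d/4}$. Take $\Cal{C}$ maximal among subspaces with $\Cal{C}\cap Y=\set{0}$. Since $Y$ is closed under scalars, maximality gives $\Cal{C}+Y=R$, and so $\dim\Cal{C}\geq d/4$. If $x\in\Cal{C}$ is non-zero, then $\dim xR>d/2$. Thus $\Ann(x)$ has dimension less than $d/2$ and lies in $Y$. It follows that $(xR+\Cal{C}^\perp)^\perp=\Ann(x)\cap\Cal{C}=\set{0}$.
\end{proof}

\nid This is the usual Gilbert--Varshamov argument. For $R=\F_p^d$, the conclusion says that any two non-zero words of $\Cal{C}$ have overlapping supports. Such codes are called \emph{intersecting}; see \cite{CL}. For each $\F_p$--linear map $f\colon\Cal{C}\to R/\Cal{C}^\perp$, define a subgroup of $R^2$ by
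\[ A_f=\set{(x,z)~:~x\in\Cal{C},\ z+\Cal{C}^\perp=f(x)}. \]

\begin{prop}\label{Twisted}
The subgroups $A_f$ are distinct, and there are at least $p^{d^2/16}$ of them. For any $f$ and $g$, there is a bijection $A_f\to A_g$ that sends each element to one of its shears.
\end{prop}

\begin{proof}
The group $A_f$ determines $f$, and the number of maps $f$ is $p^{(\dim\Cal{C})^2}$. For each $x$ in $\Cal{C}$, choose $y_x$ in $R$ with $xy_x+\Cal{C}^\perp=g(x)-f(x)$. This is trivial for $x=0$, and is possible otherwise by Lemma \ref{Code}. The required bijection is $(x,z)\mapsto(x,z+xy_x)$.
\end{proof}

\paragraph{4. Broad plan.}

As in \cite{BLu}, class field towers supply arithmetic lattices defined over fields $k$ of degree $d$ whose covolume is only exponential in $d$. We place the groups $A_f$, with $R=\Cal{O}_k/p\Cal{O}_k$, in the Lie algebra of the level $p^2$ congruence quotient. Only one root group is needed for this, so type $\mathrm{A}_1$ is no exception. We obtain $p^{d^2/16}$ isospectral manifolds of volume exponential in $d$. As in \cite{McR}, we then separate them by counting: each isometry class contains only exponentially many.

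\section{Lattices of small covolume}

\nid The construction in this section is that of Belolipetsky and Lubotzky \cite[\S\S3, 6, 8]{BLu}, adjusted so that a fixed prime stays unramified. We give the details because we need this control.

\paragraph{1. Number fields.}

By Golod and Shafarevich \cite{GS}, some real quadratic field $F_0$ has an infinite, totally real $2$--class field tower. Inside it we choose fields $F_0\subset F_1\subset\cdots$ with $[F_{i+1}:F_i]=2$. They all have the same root discriminant. We fix a prime $p\geq17$ that is unramified in $F_0$ and does not divide the order of the center of the simply connected complex simple group of the type of $G$.

\begin{lemma}\label{Signs}
Let $E$ be a number field of degree $d$ and $w$ a real place of $E$. There is $\alpha_w\in1+p\Cal{O}_E$ that is negative at $w$, is positive at all other real places, and has norm at most $(4p)^{2d}D_E$ in absolute value.
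\end{lemma}

\begin{proof}
By Minkowski's theorem, there is a non-zero $\theta\in\Cal{O}_E$ of absolute value at most $(2p)^{d-1}D_E^{1/2}$ at $w$ and at most $1/(2p)$ at every other archimedean place. Its norm is a non-zero integer, so its absolute value at $w$ is at least $1$. Take $\alpha_w=1-p^2\theta^2$.
\end{proof}

\nid Suppose that $\alpha=\pm\prod_{w\in T}\alpha_w$ for a set $T$ of real places of $E$. The relative discriminant of $E(\sqrt\alpha)/E$ divides $4\alpha$. Hence this extension is unramified above $p$, and the root discriminant of $E(\sqrt{\alpha})$ is bounded in terms of $p$, $\abs{T}$, and the root discriminant of $E$.

\paragraph{2. Algebraic groups.}

Suppose that $G$ has $a$ absolutely simple factors and $b$ complex factors. Let $k=F_i(\sqrt\alpha)$, where $\alpha=\prod_{w\in T}\alpha_w$ and $\abs{T}=b$; thus $k=F_i$ if $b=0$. For large $i$, the field $k$ has exactly $b$ complex places and more than $a$ real places. Set $d=[k:\Q]$. As $i$ increases by one, $d$ doubles.\smallskip

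\nid To $a$ of the real places of $k$ we assign the simply connected algebraic $\R$--groups corresponding to the absolutely simple factors of $G$. To every other real place we assign the compact simply connected group of the same type. Each assigned group is an inner or an outer form of the split group. By Lemma \ref{Signs}, there is $\beta=\pm\prod_{w\in T'}\alpha_w$ in $k$, with $\abs{T'}\leq a$, that is negative at exactly those real places whose assigned group is outer. Put $l=k(\sqrt\beta)$. Then $p$ is unramified in $l$, and the root discriminants of $k$ and $l$ are bounded independently of $i$.\smallskip

\nid Let $\B{G}_0$ be the quasi-split, simply connected, absolutely almost simple $k$--group of our type with splitting field $l$. At each real place, the assigned group is an inner form of $\B{G}_0$. Fix a place $\nu_0$ of $k$ above $2$. There is an inner form $\B{G}$ of $\B{G}_0$ that is isomorphic to the assigned group at each real place and is quasi-split at every finite place other than $\nu_0$; see \cite{PR} and \cite[Proposition 6.1]{BLu}. (By \cite[Theorem 1.2 and Proposition 2.6]{Kottwitz}, the obstruction to globalizing a collection of local inner forms lies in a finite abelian group, onto which the classes at any one finite place surject.) We have a surjective homomorphism with compact kernel
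\[ \phi\colon\B{G}(k\otimes\R)\longrightarrow G. \]

\paragraph{3. Principal arithmetic lattices.}

Call a finite place of $k$ \emph{bad} if it is $\nu_0$ or is ramified in $l$. Choose a coherent collection of parahoric subgroups $P_\nu$ of $\B{G}(k_\nu)$ that are hyperspecial at all places that are not bad, and set
\[ \Lambda=\B{G}(k)\cap\prod_\nu P_\nu. \]
Then $\phi(\Lambda)$ is an irreducible lattice in $G$. It is cocompact because $\B{G}$ is compact at some real place. By the Strong Approximation Theorem \cite[Theorem 7.12]{PlR}, $\Lambda$ is dense in $\prod_\nu P_\nu$.

\begin{prop}\label{Volume}
There is a constant $C_0$, depending only on $X$ and $p$, such that every torsion free subgroup $\Gamma$ of finite index in $\Lambda$ satisfies $\vol(\Gamma\backslash X)\leq C_0^d\,[\Lambda:\Gamma]$.
\end{prop}

\begin{proof}
In Prasad's normalization of Haar measure, the compact factors of $\B{G}(k\otimes\R)$ have volume one and the measure on the other factors depends only on $G$. So it suffices to bound the covolume of $\Lambda$. By Prasad's formula \cite[Theorem 3.7]{Prasad} (see also \cite[\S4]{BLu}), this equals
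\[ D_k^{N/2}\bigl(D_l/D_k^{[l:k]}\bigr)^{s/2}\kappa^d\prod_\nu e_\nu, \]
where $s$ and $\kappa$ are bounded in terms of the type. Each local factor has the form $e_\nu=q_\nu^{(m+m')/2}/\abs{\B{M}_\nu(\F_\nu)}$, with $m,m'\leq N$ and $\B{M}_\nu$ the reductive quotient of $P_\nu$. In particular $e_\nu\leq q_\nu^N$. The product of $q_\nu$ over the bad places is at most $2^dD_l$. At every other place, $m=m'=N$, and the order formula for finite groups of Lie type gives $e_\nu\leq(1-q_\nu^{-2})^{-N}$. These places contribute at most $\zeta_k(2)^N\leq\zeta(2)^{Nd}$. The result follows since the root discriminants of $k$ and $l$ are bounded.
\end{proof}

\section{Proof of Theorem \ref{Lower}}\label{LowerSection}

\nid We keep the notation of the previous section and put $R=\Cal{O}_k/p\Cal{O}_k$. Since $p$ is unramified in $k$, this is a product of finite fields, of dimension $d$ over $\F_p$.

\paragraph{1. Maps onto finite groups.}

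No place above $p$ is bad. Thus, for $\nu\mid p$, we have $P_\nu=\Cal{G}_\nu(\Cal{O}_\nu)$ for a semisimple group scheme $\Cal{G}_\nu$ over $\Cal{O}_\nu$. Set
\[ P=\prod_{\nu\mid p}P_\nu,\qquad L=\prod_{\nu\mid p}\Lie(\Cal{G}_\nu), \]
and let $P(j)$ be the kernel of reduction modulo $p^j$ on $P$. The Lie algebra $L$ is free of rank $N$ over $\Cal{O}_k\otimes\Z_p$. As $p$ is odd and unramified, the following facts are standard. The group $P(1)$ is a torsion free pro--$p$ group, and $\exp$ maps $p^jL$ bijectively onto $P(j)$ for $j\geq1$. The map $\exp(pY)\mapsto Y$ induces an isomorphism
\[ P(1)/P(2)\cong L/pL. \]
Under it, conjugation by $P$ becomes the adjoint action of $P/P(1)=\prod_{\nu\mid p}\Cal{G}_\nu(\F_\nu)$. We set $Q=P/P(2)$ and note that $\abs{Q}\leq p^{3Nd}$.

\paragraph{2. Shears in the Lie algebra.}

For $\nu\mid p$, the special fiber of $\Cal{G}_\nu$ has a Borel subgroup and a maximal torus in it that are defined over $\F_\nu$. The highest root is Galois invariant, so its root group and its coroot are defined over $\F_\nu$. Let $u_\nu$ be an $\F_\nu$--isomorphism from the additive group onto this root group. Let $e_\nu$ and $h_\nu$ be the derivatives of $u_\nu$ and of the coroot. Collecting these over all $\nu\mid p$, we obtain $R$--linearly independent elements $h,e$ of $L/pL$ and elements $u(y)$ of $P/P(1)$, for $y\in R$, such that
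\[ \Ad(u(y))(xh+ze)=xh+(z-2xy)e. \]
We identify $R^2$ with $Rh\oplus Re$, and hence with a subgroup of $Q$. Since $2$ is a unit in $R$, every shear is realized by conjugation in $Q$. By Proposition \ref{Twisted}, the groups $A_f$ are pairwise almost conjugate in $Q$.

\paragraph{3. Subgroups via pullbacks.}

Let $U_f\subset P(1)$ be the preimage of $A_f$ in $P$, and let $L_f$ be the preimage of $A_f$ in $L$. Then
\[ U_f=\exp(pL_f),\qquad pL\subset L_f\subset L. \]
Let $\Gamma$ be any finite index subgroup of $\Lambda$ that is dense in $P$. For Theorem \ref{Lower} we will take $\Gamma=\Lambda$. The group $\Gamma_f=\Gamma\cap U_f$ is torsion free and dense in $U_f$, and so
\[ M_f(\Gamma)=\Gamma_f\backslash X \]
is an $X$--manifold. The group $Q\cong\Gamma/(\Gamma\cap P(2))$ acts by isometries on the closed manifold $(\Gamma\cap P(2))\backslash X$, and $M_f(\Gamma)$ is the quotient by $A_f$. Thus the manifolds $M_f(\Gamma)$ form a Sunada family.

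\paragraph{4. Isometries of distinct covers.}

The next two lemmas take the place of \cite[Corollary 5.3]{BLu}, which is used for this purpose in \cite{McR} and \cite{BLi}. Let $\overline{\B{G}}$ be the adjoint group of $\B{G}$. Write $f\sim g$ if $U_f$ and $U_g$ are conjugate under $\overline{\B{G}}(k\otimes\Q_p)$. This relation does not depend on $\Gamma$.

\begin{lemma}\label{LocalCount}
Each $\sim$--class has at most $p^{2N^2d}$ elements.
\end{lemma}

\begin{proof}
Fix $f$, suppose that $\sigma U_f\sigma^{-1}=U_g$, and put $T=\Ad(\sigma)$. Then $T$ is linear over $k\otimes\Q_p$ and $TL_f=L_g$. As $T(pL)\subset L$, we have $T\in p^{-1}\End(L)$, where endomorphisms are taken over $\Cal{O}_k\otimes\Z_p$. The group $L_g=TL_f+pL$ depends only on the class of $T$ modulo $p\End(L)$. There are $p^{2N^2d}$ such classes.
\end{proof}

\begin{lemma}\label{GlobalToLocal}
If $\phi(\Gamma_f)$ and $\phi(\Gamma_g)$ are conjugate in $G$, then $f\sim g$.
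\end{lemma}

\begin{proof}
Project to one simple factor of $G$, say the one at the archimedean place $w$. We obtain $\sigma\in\overline{\B{G}}(k_w)$ conjugating the image of $\Gamma_f$ in $\overline{\B{G}}(k)$ onto that of $\Gamma_g$. These images are Zariski dense. Hence conjugation by $\sigma$ is defined over $k$, and $\sigma\in\overline{\B{G}}(k)$. If $Z$ is the center of $\B{G}(k)$, then $\sigma\Gamma_f\sigma^{-1}Z=\Gamma_gZ$. Taking closures in $\B{G}(k\otimes\Q_p)$ gives $\sigma U_f\sigma^{-1}Z=U_gZ$. Since $Z$ is central of order prime to $p$, this group has a unique Sylow pro--$p$ subgroup. Therefore $\sigma U_f\sigma^{-1}=U_g$.
\end{proof}

\nid Let $I$ be a set of representatives for the $\sim$--classes. By Proposition \ref{Twisted} and Lemma \ref{LocalCount},
\begin{equation}\label{SizeOfI}
\abs{I}\geq p^{d^2/16-2N^2d}.
\end{equation}
Two $X$--manifolds are isometric exactly when their lattices are conjugate in $\Isom(X)$, and an $\Isom(X)$--conjugacy class is a union of at most $c_X$ classes under $G$. Lemma \ref{GlobalToLocal} thus yields the following.

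\begin{prop}\label{Isometries}
An isometry class contains $M_f(\Gamma)$ for at most $c_X$ elements $f$ of $I$.
\end{prop}

\paragraph{5. Proof of Theorem \ref{Lower}.}

Take $\Gamma=\Lambda$. By Proposition \ref{Volume}, the manifolds $M_f(\Lambda)$ have volume at most $C_1^d$, where $C_1=C_0p^{3N}$ and we may assume $C_1>1$. By (\ref{SizeOfI}) and Proposition \ref{Isometries}, they represent at least $p^{d^2/20}$ isometry classes once $d$ is large. Given a large $t$, choose the largest of our degrees $d$ with $C_1^d\leq t$. Consecutive degrees differ by a factor of two, so $d>\log t/(2\log C_1)$. Together with Theorem \ref{Sunada}, this gives
\begin{equation}\label{LowerStar}
\SD_X(t)\geq\SD^*_X(t)\geq t^{c\log t},\qquad c=\frac{\log p}{80(\log C_1)^2}.
\end{equation}
\qed

\section{Counting almost conjugate subgroups}

\nid In this section we prove Theorem \ref{Upper}. Fix $Q$ and $V$, and call a subgroup $H$ \emph{admissible} if $\C[Q/H]$ embeds in $V$. An admissible subgroup has index at most $n$. We give all representations invariant inner products, and write $\pi_W$ for the orthogonal projection onto a subspace $W$. We fix $\eps\in(0,1)$, put $\lambda=\log n$, and assume that $n$ is large in terms of $\eps$. Implied constants depend only on $\eps$.\smallskip

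\nid The idea is to specify $H$ by a list of its elements. Suppose that $b$ points of $Q/H$ lie in $H$--orbits of bounded size. After passing to a subfamily, we show that each element of the list costs about $\log b$ bits, and that about $\lambda-\log b$ elements nearly determine $H$. The product of these numbers is at most $\lambda^2/4$.

\subsection{Three lemmas}

\nid In the first two lemmas, $B$ is a finite group, $(\rho,W)$ is a representation of $B$ of dimension at most $n$, and $x_1,x_2,\dots$ are independent uniform elements of $B$.

\begin{lemma}\label{Halving}
The expected value of $\dim W^{\langle x_1,\dots,x_s\rangle}-\dim W^B$ is at most $2^{-s}n$.
\end{lemma}

\begin{proof}
We may assume that $W^B=0$. Let $U$ be a subspace of $W$, and let $U_x$ be the space of vectors in $U$ fixed by $x$. Computing in an orthonormal basis of $U$ that extends one of $U_x$, we find
\[ \mathrm{Re}\,\tr(\pi_U\rho(x))\geq \dim U_x-(\dim U-\dim U_x). \]
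The left side has mean zero over $x\in B$, so $\dim U_x$ has mean at most $\frac12\dim U$. Now iterate.
\end{proof}

\begin{lemma}\label{LargeDegree}
There is a constant $D$, depending only on $\eps$, with the following property. If $\ell\geq\eps\lambda$, then with probability at least $1/2$, no irreducible constituent of $W$ of degree greater than $D$ has a non-zero vector fixed by all of $x_1,\dots,x_\ell$.
\end{lemma}

\begin{proof}
Put $\theta=2^{-6/\eps}$ and $s=\lceil2/\theta\rceil$, and choose $D$ with $s^4/D^2\leq\theta^{2s}$. Let $u=\lfloor\ell/2\rfloor$. Since $n$ is large, $u\geq s$ and $\theta^u\leq n^{-2}$. Consider an irreducible representation $\rho$ of degree $\Delta>D$ and character $\chi$, and let $U_j$ be the space fixed by $x_1,\dots,x_j$.

Suppose that $x_1,\dots,x_s$ fix a subspace of dimension greater than $\theta\Delta$. In the Hilbert--Schmidt norm,
\[ 2s\Delta\leq s^2\theta\Delta\leq\Bigl\|\sum_{i=1}^s\rho(x_i)\Bigr\|^2=s\Delta+\sum_{i\neq j}\chi(x_i^{-1}x_j). \]
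Hence $|\chi(x_i^{-1}x_j)|\geq\Delta/s$ for some $i\neq j$. As $\abs{\chi}^2$ has mean $1$, this has probability at most $s^4/\Delta^2\leq\theta^{2s}$. The elements $x_1,\dots,x_u$ contain at least $u/(2s)$ disjoint blocks of length $s$. Therefore $\dim U_u>\theta\Delta$ with probability at most $\theta^u$.

Next, writing $x=x_{j+1}$, we have
\[ \dim U_{j+1}\leq\dim(U_j\cap xU_j)\leq\tr(\pi_{U_j}\pi_{xU_j}). \]
By Schur's lemma, the right side has mean $(\dim U_j)^2/\Delta$ over $x$. So if $\dim U_u\leq\theta\Delta$, the conditional mean of $\dim U_{2u}$ is at most $\theta^u\Delta$. Altogether, $U_\ell\neq0$ with probability at most $2\Delta\theta^u\leq2\Delta n^{-2}$. The degrees of the constituents of $W$ add up to at most $n$, so the total probability of failure is at most $2/n$.
\end{proof}

\begin{lemma}\label{Neighbors}
Let $H_0$ be admissible and $r$ a positive integer. The number of admissible subgroups $H$ with $\abs{H}=\abs{H_0}$ that have an orbit of size at most $r$ on $Q/H_0$ is at most $2^{r!}r^rn^{2r+1}$.
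\end{lemma}

\begin{proof}
Given such an $H$, there is a conjugate $H_1$ of $H_0$ for which $K=H\cap H_1$ has index at most $r$ in $H$, and hence also in $H_1$. There are at most $n$ choices for $H_1$. The set $H_1/K$ is an $H_1$--orbit in $Q/H$, so $\C[H_1/K]$ embeds in the restriction of $V$ to $H_1$. The kernel of the action of $H_1$ on $H_1/K$ is therefore the intersection of the kernels of at most $r$ irreducible constituents of this restriction. This leaves at most $n^r$ choices for the kernel. The kernel has index at most $r!$ in $H_1$, so there are then at most $2^{r!}$ choices for $K$. Finally, $H$ is a union of at most $r$ of the at most $nr$ cosets of $K$ in $Q$.
\end{proof}

\subsection{Passing to a subfamily}

\nid For a subgroup $H$ and $y\in Q$, let $\delta_H(y)=\abs{HyH}/\abs{H}$ be the size of the $H$--orbit of the point $yH$ of $Q/H$. We have
\begin{equation}\label{Submult}
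\delta_H(1)=1,\qquad\delta_H(y^{-1})=\delta_H(y),\qquad\delta_H(yz)\leq\delta_H(y)\delta_H(z).
\end{equation}
The next proposition says that the members of a large subfamily almost normalize one fixed member. Its proof selects a scale by pigeonholing conditional entropies, a familiar device (compare \cite{Tao}). We use only basic properties of entropy, for which we refer to \cite[Chapter 2]{CT}.

\begin{prop}\label{Regular}
There are integers $m$ and $r$, depending only on $\eps$, with the following property. Let $\Cal{F}$ be a non-empty set of admissible subgroups of the same order. Then there are $H'\in\Cal{F}$ and a subset $\Cal{F}_1$ of $\Cal{F}$ with
\[ \abs{\Cal{F}_1}\geq m^{-2}n^{-3\lceil\eps\lambda\rceil}\abs{\Cal{F}} \]
such that each $H\in\Cal{F}_1$ has a subgroup $H^*$ of index at most $m$ on which $\delta_{H'}\leq r$.
\end{prop}

\begin{proof}
Let $h$ be the common order, so that $\abs{Q}\leq nh$. Choose $\B{H}$ uniformly from $\Cal{F}$, and then choose $x_1,x_2,\dots$ independently and uniformly from $\B{H}$. This sequence is exchangeable. Given $x_1,\dots,x_j$, the group $\B{H}$ is uniform among the members of $\Cal{F}$ containing these elements.\smallskip

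\nid\emph{Step 1: choosing a scale.} The conditional entropies $\varphi_j=\Ent(x_j\mid x_1,\dots,x_{j-1})$ lie between $\log h$ and $\log h+\lambda$. Put $\ell_0=\lceil\eps\lambda\rceil$. The differences $\varphi_{\ell+1}-\varphi_{\ell+3}$, for $\ell=\ell_0,\ell_0+2,\dots,3\ell_0-2$, have sum at most $\lambda$. We fix such an $\ell$ for which the difference is at most $1/\eps$, and write
\[ a=(x_1,\dots,x_\ell),\qquad x=(x_{\ell+1},x_{\ell+2}),\qquad y=x_{\ell+3}. \]
Let $\B{H}'$ be uniform among the members of $\Cal{F}$ containing $x_1,\dots,x_{\ell+2}$, and conditionally independent of $(\B{H},y)$ given $(a,x)$. Then $(a,x,\B{H}')$ has the same law as $(a,x,\B{H})$. By conditional independence and exchangeability, the conditional mutual information satisfies
\begin{equation}\label{Information}
\mathrm{I}\bigl(y;(x,\B{H}')\mid a\bigr)=\mathrm{I}(y;x\mid a)=\varphi_{\ell+1}-\varphi_{\ell+3}\leq1/\eps.
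\end{equation}

\nid\emph{Step 2: a likely coincidence.} Let $\omega$ be the point $y\B{H}'$ of $Q/\B{H}'$, and let $E$ be the event that $x_{\ell+1}\omega=x_{\ell+2}\omega$. We claim that $\Pr(E)\geq1/(4D)$, with $D$ as in Lemma \ref{LargeDegree}.

Put $K=\B{H}\cap\B{H}'$; it contains $x_1,\dots,x_{\ell+2}$. The $\B{H}$--orbit $\Omega$ of the trivial coset in $Q/\B{H}'$ is isomorphic to $\B{H}/K$. Given $\B{H}$, $\B{H}'$, $a$, and $x$, the point $\omega$ is uniform in $\Omega$. Since $\B{H}'$ is admissible, every irreducible constituent of $\C[\Omega]$ occurs in the restriction of $V$ to $\B{H}$. By Frobenius reciprocity, each has a non-zero $K$--fixed vector. So by Lemma \ref{LargeDegree}, with probability at least $1/2$, they all have degree at most $D$. In that case, if $m_\chi$ are their multiplicities, the number of $K$--orbits on $\Omega$ is
\[ \sum_\chi m_\chi^2\geq\sum_\chi m_\chi\geq\abs{\Omega}/D. \]
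The average of $1/\abs{K\omega}$ over $\omega\in\Omega$ is the number of $K$--orbits divided by $\abs{\Omega}$. Hence the expected value of $1/\abs{K\omega}$ is at least $1/(2D)$.

By the Cauchy--Schwarz inequality, the proportion of pairs $(i,j)\in\set{1,\dots,\ell+2}^2$ with $x_i\omega=x_j\omega$ is at least $1/\abs{K\omega}$. The joint law of our variables is symmetric in $x_1,\dots,x_{\ell+2}$, so every pair with $i\neq j$ has probability $\Pr(E)$. Thus $\Pr(E)\geq1/(2D)-1/(\ell+2)$, and the claim follows as $n$ is large.\smallskip

\nid\emph{Step 3: decoupling.} Define a second law $\Pr^*$ for $(a,x,\B{H}',y)$ by keeping the laws of $(a,x,\B{H}')$ and of $(a,y)$, but making $y$ conditionally independent of $(x,\B{H}')$ given $a$. The relative entropy of $\Pr$ with respect to $\Pr^*$ is the quantity (\ref{Information}). The data processing inequality, applied to the indicator of $E$, gives
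\[ \Pr(E)\log\frac{1}{\Pr^*(E)}\leq1+\frac1\eps. \]
Hence $\Pr^*(E)\geq\eta$, where $\eta=2^{-4D(1+1/\eps)}$.

Let $\Cal{F}_a$ be the set of members of $\Cal{F}$ containing the entries of $a$. Under $\Pr^*$ and given $a$, the group $\B{H}'$ is uniform in $\Cal{F}_a$, and $y$ is a uniform element of an independent uniform member of $\Cal{F}_a$. Moreover, given $a$, $\B{H}'$, and $y$, the elements $x_{\ell+1},x_{\ell+2}$ are independent and uniform in $\B{H}'$. Therefore $\Pr^*(E)$ is the $\Pr^*$--expectation of $1/\delta_{\B{H}'}(y)$.

Each of the at most $(nh)^\ell$ values of $a$ has probability $\abs{\Cal{F}_a}/(\abs{\Cal{F}}h^\ell)$. So the values with $\abs{\Cal{F}_a}<\frac\eta2n^{-\ell}\abs{\Cal{F}}$ have total probability at most $\eta/2$. We can thus fix $a$ and $H'\in\Cal{F}_a$ such that
\[ \abs{\Cal{F}_a}\geq\frac\eta2\,n^{-\ell}\abs{\Cal{F}}\qquad\text{and}\qquad\frac1{\abs{\Cal{F}_a}}\sum_{H\in\Cal{F}_a}\frac1h\sum_{y\in H}\frac1{\delta_{H'}(y)}\geq\frac\eta2. \]

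\nid\emph{Step 4: the subgroups $H^*$.} Put $m=\lceil8/\eta\rceil$. Let $\Cal{F}_1$ consist of those $H\in\Cal{F}_a$ on which $1/\delta_{H'}$ has average at least $\eta/4$. Then $\abs{\Cal{F}_1}\geq\frac\eta4\abs{\Cal{F}_a}$, which gives the stated size. For $H\in\Cal{F}_1$, the set
\[ Y=\set{y\in H~:~\delta_{H'}(y)\leq m} \]
has at least $h/m$ elements. By (\ref{Submult}), it is symmetric and contains $1$. It generates a subgroup $H^*$ of index at most $m$. Every element of $H^*$ is a product of at most $3m$ elements of $Y$. Otherwise there would be elements $g_0,\dots,g_m$ of word lengths $0,3,\dots,3m$, and the $m+1$ subsets $g_iY$ of $H$ would be disjoint. By (\ref{Submult}), we may take $r=m^{3m}$.
\end{proof}

\subsection{Proof of Theorem \ref{Upper}}

\nid Let $m$ and $r$ be as in Proposition \ref{Regular}. For admissible $H$, let $b(H)$ be the number of points of $Q/H$ lying in $H$--orbits of size at most $r$. Both $b(H)$ and $[Q:H]$ lie between $1$ and $n$. At the cost of a factor $n^2$, it suffices to bound a set $\Cal{F}$ of admissible subgroups that have the same order $h$ and the same value $b(H)=b$. Take $H'$, $\Cal{F}_1$, and the subgroups $H^*$ from Proposition \ref{Regular}. All the $H^*$ lie in the set
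\[ S=\set{y\in Q~:~\delta_{H'}(y)\leq r},\qquad\abs{S}=bh. \]
Put $s=\lceil\log(8rn/b)\rceil$. We call a pair $(H,z)$, with $H\in\Cal{F}_1$ and $z\in(H^*)^s$, \emph{good} if the group $\langle z\rangle$ generated by the entries of $z$ satisfies
\begin{equation}\label{Good}
\dim V^{\langle z\rangle}-\dim V^{H^*}\leq\frac b{4r}.
\end{equation}
By Lemma \ref{Halving} and Markov's inequality, there are at least $\frac12\abs{\Cal{F}_1}(h/m)^s$ good pairs.\smallskip

\nid We claim that each $z\in S^s$ lies in at most $n^{O(1)}$ good pairs. Fix one good pair $(H_0,z)$, if there is any, and let $(H,z)$ be any good pair with the same $z$. Since $\langle z\rangle\subset H_0$ and $b(H_0)=b$, the group $\langle z\rangle$ has at least $b/r$ orbits of size at most $r$ on $Q/H_0$. Suppose that none of these is an $H^*$--orbit. An $H^*$--orbit that splits into $j\geq2$ orbits of $\langle z\rangle$ accounts for $j-1\geq j/2$ additional orbits. So $\langle z\rangle$ has at least $b/(2r)$ more orbits on $Q/H_0$ than $H^*$ has. As $\C[Q/H_0]$ is a direct summand of $V$, this contradicts (\ref{Good}). Hence $H^*$ has an orbit of size at most $r$ on $Q/H_0$, and $H$ has an orbit of size at most $mr$. The claim now follows from Lemma \ref{Neighbors}.\smallskip

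\nid Comparing the two counts gives $\frac12\abs{\Cal{F}_1}(h/m)^s\leq(bh)^sn^{O(1)}$. Since $s=\lambda-\log b+O(1)$,
\[ \log\abs{\Cal{F}_1}\leq(\lambda-\log b)\log b+O(\lambda)\leq\frac{\lambda^2}4+O(\lambda). \]
By Proposition \ref{Regular}, $\log\abs{\Cal{F}}\leq(\frac14+3\eps)\lambda^2+O(\lambda)$. As $\eps$ was arbitrary, the first assertion of the theorem holds. For the second, take $V=\C[Q/H]$ for one of the almost conjugate subgroups $H$. \qed

\section{Isospectral growth}

\nid We now deduce Corollary \ref{HigherRank} and Theorem \ref{SunadaGrowth}. Both use the theorem of Kazhdan and Margulis \cite{KM}: there is $v_X>0$ such that every quotient of $X$ by a lattice in $\Isom(X)$ has volume at least $v_X$.

\paragraph{Proof of Corollary \ref{HigherRank}.}

The lower bound is Theorem \ref{Lower}. By \cite[Theorems 1 and 8.1]{BLu}, the two conjectures imply that $G$ has at most $t^{C\log t}$ conjugacy classes of irreducible lattices of covolume at most $t$, for some $C$ and all large $t$. Both conjectures are known outside types $\mathrm{A}_n$, $\mathrm{D}_4$, $\mathrm{E}_6$; see \cite[\S1]{BLu} and the references there. It remains to account for lattices $\Gamma$ in $\Isom(X)$ that do not lie in $G$. Such a $\Gamma$ normalizes $\Gamma_0=\Gamma\cap G$ and contains it with index at most $c_X$. The normalizer of $\Gamma_0$ is a lattice, so it contains $\Gamma_0$ with index at most $c_Xt/v_X$ when $\vol(\Gamma\backslash X)\leq t$. Hence each $\Gamma_0$ arises from at most $(c_Xt/v_X)^{c_X}$ groups $\Gamma$, and we need only enlarge $C$. \qed

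\paragraph{Proof of Theorem \ref{SunadaGrowth}.}

The general lower bound is (\ref{LowerStar}). In a Sunada family of volume at most $t$,
\[ [Q:H_i]=\vol(H_i\backslash M)/\vol(Q\backslash M)\leq t/v_X, \]
so the upper bound follows from Theorem \ref{Upper}.\smallskip

\nid For the last assertion, we run the argument of \cite{BGG} and \cite{McR} in characteristic two and keep track of the constant. For these $X$, there is a torsion free, cocompact, non-arithmetic lattice $\Gamma$ that surjects onto a free group of rank two. This is clear for surfaces. In the other cases it follows from \cite{GPS}, \cite{Lubotzky}, and \cite{Livne}, as noted in \cite{McR}. For each $m$, a subgroup of index $3m-1$ in $\Gamma$ surjects onto a free group of rank $3m$, and hence onto $N_3(\F_{2^m})$. Pull back the $2^{m^2}$ almost conjugate subgroups of index $4^m$ described in Section 2. We obtain $2^{m^2}$ subgroups of index less than $3m4^m$ in $\Gamma$, and these define a Sunada family.\smallskip

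\nid An isometry of $X$ that conjugates one of these subgroups to another lies in the commensurator of $\Gamma$. By Margulis \cite[Theorem 1, p.~2]{Margulis}, the commensurator contains $\Gamma$ with finite index. So each isometry class accounts for $O(m4^m)$ of our subgroups, and the family has $2^{m^2-O(m)}$ isometry classes. Given $t$, take the largest $m$ with $3m4^m\vol(\Gamma\backslash X)\leq t$. Then $m=(\frac12-o(1))\log t$, and so $\log\SD_X^*(t)\geq(\frac14-o(1))(\log t)^2$. \qed

\section{Isospectral towers}

\nid We finish with the proof of Theorem \ref{Towers}, using the notation of Section \ref{LowerSection}. Our manifolds were distinguished at the places above $p$ alone, so we are free to pass to covers at another place.\smallskip

\nid Choose a strictly decreasing sequence of open subgroups $P_{\nu_0}=K_0\supset K_1\supset\cdots$, and put $\Lambda_j=\Lambda\cap K_j$. By strong approximation, $\Lambda_j$ is dense in $K_j\times P$. Hence, for each $f$, the manifolds $M_f(\Lambda_j)$ form an infinite tower of proper finite covers. For each $j$, Section \ref{LowerSection} applies with $\Gamma=\Lambda_j$, and so the $M_f(\Lambda_j)$ are pairwise isospectral.\smallskip

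\nid By Proposition \ref{Isometries}, there is $I_0\subset I$ with $\abs{I_0}\geq\abs{I}/c_X$ such that the $M_f(\Lambda_0)$, $f\in I_0$, are pairwise non-isometric. Likewise, for each $j\geq1$, there is $I_j\subset I_0$ with $\abs{I_j}\geq\abs{I}/c_X^2$ such that the $M_f(\Lambda_j)$, $f\in I_j$, are pairwise non-isometric. Since $I_0$ is finite, one subset $J$ equals $I_j$ for infinitely many $j$. Keep level $0$ and these levels. We obtain $\abs{J}$ towers that are pairwise isospectral and non-isometric at every level, and whose bases have volume at most $C_1^d$. By (\ref{SizeOfI}), $\abs{J}\geq p^{d^2/20}$ for large $d$. Choosing $d$ as in the proof of Theorem \ref{Lower} completes the proof. \qed

\end{document}
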